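\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Bilinear forms beyond the large sieve]{Bilinear forms with nonlinear phases beyond the large sieve, and Poisson summation on powers of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We save a power over the large sieve bound $T^{1/2}$ for bilinear forms with arbitrary coefficients and a non-degenerate phase of size $T$, whenever both variables have length at most $T^{1-\eta}$. For monomial phases we determine exactly when such a saving holds. As a consequence, we classify the Poisson summation formulas with nodes $\pm An^\theta$ and dual nodes $\pm Bn^\phi$ in the whole range $\theta+\phi>1$: only the classical ones exist.

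The proof shows that a large bilinear form forces large matrix coefficients at every step of a filtration by iterated commutators. Far enough down, the commutators are nearly scalar and the coefficients cancel.
\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a smooth real function on a neighbourhood of $\Omega=[1,2]^2$ such that $f_{xy}$ does not vanish. For $M,N,T\ge1$, let $\Delta=\Delta_f(M,N,T)$ be the smallest constant for which
$$\Big|\sum_{M\le m\le 2M}\ \sum_{N\le n\le 2N}\alpha_m\beta_n\, e\Big(Tf\Big(\frac mM,\frac nN\Big)\Big)\Big|\le\Delta\|\alpha\|_2\|\beta\|_2$$
holds for all complex coefficients. Such forms are the ``Type II sums'' of analytic number theory, and the most common phases are the monomials $f=x^\theta y^\phi$.

\subsubsection*{Earlier bounds} The trivial bound is $\Delta\ll(MN)^{1/2}$. The following improvements are known.
\begin{itemize}
\item For monomials, the double large sieve (Bombieri and Iwaniec \cite[Lemma 2.4]{BI}, 1986) gives
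\begin{equation}\label{e:ls}
\Delta\ll\big((T+M)(T+N)/T\big)^{1/2}.
\end{equation}
\item Stronger bounds follow by differencing before applying the large sieve (Fouvry and Iwaniec \cite{FI}, 1989; Robert and Sargos \cite{RS}, 2006). For $M=N$ and bounded coefficients, the main theorem of \cite{RS} improves on \eqref{e:ls} when $M\le T^{2/3-\eta}$.
\item If $f$ is linear in one variable, or if $M=N$ and $f$ depends only on $x-y$, the problem reduces to exponential sums without coefficients. Van der Corput's method \cite{GK} then applies.
\end{itemize}

For $M,N\le T$, the bound \eqref{e:ls} reads
\begin{equation}\label{e:barrier}
\Delta\ll T^{1/2}.
\end{equation}
This is what Plancherel's theorem gives, and it ignores the fact that $m$ and $n$ are integers beyond their being well spaced. Since $\Delta\gg\max(M,N)^{1/2}$, a power saving over \eqref{e:barrier} requires $M,N\le T^{1-\eta}$ for some $\eta>0$. For a general monomial with $M$ and $N$ near the top of this range, say $M=N=T^{9/10}$, we know of no earlier saving. We obtain one throughout the range.

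\medskip

\textbf{Theorem A.} (see Corollary \ref{c:main} and Example \ref{ex:sharp}) \emph{Let $f=x^\theta y^\phi$ with $\theta\phi\ne0$. The following are equivalent.
\begin{enumerate}
\item For each $\eta>0$ there is $\delta>0$ such that $\Delta_f(M,N,T)\ll T^{1/2-\delta}$ for all $M,N\le T^{1-\eta}$.
\item There is no positive integer $b$ with $\{\theta,\phi\}=\{1,1/b\}$.
\end{enumerate}}

\begin{remark}
Theorem A is a case of Theorem \ref{t:main}, which treats general smooth phases and has an explicit $\delta$. That theorem is a bilinear analogue of the $j$-th derivative test, with a Poisson bracket of length $j$ in place of the derivative. Its range is sharp for every $j$.
\end{remark}

Our main application concerns summation formulas. By a \emph{Poisson formula} on a pair $(\Lambda,\Lambda')$ of closed discrete subsets of $\R$ we mean a non-zero tempered distribution $\mu=\sum_{\lambda\in\Lambda}a_\lambda\delta_\lambda$ whose Fourier transform has the form $\sum_{\nu\in\Lambda'}b_\nu\delta_\nu$. For $A,\theta>0$ put
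$$\Lambda(A,\theta)=\{\pm An^\theta:n=0,1,2,\dots\},$$
and consider the pair $(\Lambda(A,\theta),\Lambda(B,\phi))$. When $\theta=\phi=1/2$ there are non-classical formulas, due to Guinand \cite{Gu}, Meyer \cite{Me}, and Radchenko and Viazovska \cite{RV}. When $\theta+\phi<1$ they exist in abundance, by work of Kulikov, Nazarov and Sodin \cite{KNS} that followed Ramos and Sousa \cite{RaSo}. When $\theta,\phi\ge1$ both sets are uniformly discrete, and Lev and Olevskii \cite{LO} show that only classical formulas occur. We settle the whole region $\theta+\phi>1$.

\medskip

\textbf{Theorem B.} (see Theorem \ref{t:poisson}) \emph{Let $\theta+\phi>1$. If there is a Poisson formula on $(\Lambda(A,\theta),\Lambda(B,\phi))$, then $\{\theta,\phi\}=\{1,1/b\}$ for a positive integer $b$, and the formula is a finite linear combination of translated and modulated Dirac combs.}

\begin{remark}
The closest earlier result is the theorem of Kaczorowski and Perelli \cite{KP} that the extended Selberg class has no element of degree $1<d<2$; see also \cite{BR}. It corresponds to the diagonal $\theta=\phi=1/d$, and the rigidity on that diagonal should be credited to them. Theorem B allows unequal exponents, and Theorem A excludes even a weak correlation between the two sides.
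\end{remark}

The second application is to short intervals. Let $\lambda(n)$ be the normalized Hecke eigenvalues of a holomorphic cusp form for $\mathrm{SL}_2(\Z)$. With \eqref{e:ls} in place of Theorem A, the proof of the next result would need $Y\ge X^{1/2+\eps}$.

\medskip

\textbf{Theorem C.} (see Section \ref{s:short}) \emph{For each $\eta>0$ there is $\delta>0$ such that, for $X^{1/2-\delta}\le Y\le X$,
$$\sum_{m\le X^{1/2-\eta}}\Big|\sum_{X<mn\le X+Y}\lambda(n)\Big|\ll YX^{-\delta}.$$}

\medskip

Here is an outline of the proof of Theorem A. The normalized bilinear form is an inner product $\langle u_1,u_2\rangle$, where $u_1$ lives within $1/T$ of the lattice $\Z/M$, and a Fourier integral transform of $u_2$ lives within $1/T$ of $\Z/N$. This resembles the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}. Our sets, however, have holes only at scales below $1/M$ and $1/N$, and the phase $xy$ shows that such holes are not enough.

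What we use is symmetry. The vector $u_1$ is almost fixed by a unitary operator $C_1$, multiplication by $e(Mx)$, and $u_2$ is almost fixed by a similar operator $C_2$. These operators move phase space by only $M/T$ and $N/T$. Iterated commutators of their powers therefore move it less and less, and after a bounded number of steps they act nearly as scalars. The principle that commutators of small elements are smaller still is familiar from the Solovay--Kitaev theorem \cite{DN}.

The difficulty is that $\langle u_1,u_2\rangle$ is only assumed to exceed $T^{-\delta}$, so no vector need be almost fixed by both operators. We replace almost invariance by the largeness of a single matrix coefficient. A form of van der Corput's differencing shows that this weaker property passes from a unitary to its commutators. At the last step we keep the average over the commutators, and it cancels.

Our saving is exponentially small in $1/\eta$, and we have not tried to optimize it. The method stops when $\max(M,N)$ reaches $T$. In particular it says nothing about the critical line $\theta+\phi=1$ in Theorem B.

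\section{Preliminaries}
\subsection{Basic notations}
\subsubsection*{Generalities} We write $e(t)=e^{2\pi it}$ and $\hat w(\nu)=\int w(t)e(-t\nu)\,dt$. The symbol $\E$ denotes an average or an expectation. Inner products and norms of functions are those of $L^2(\R)$. An error term in an identity between operators is measured in operator norm.

\subsubsection*{Symbols} Put $h=1/(2\pi T)$. Let $S$ be the Fr\'echet space of smooth real functions $p(x,\xi)$ on $\R^2$ that are bounded together with all their derivatives. We write $\Op(p)$ for the semiclassical Weyl quantization of $p$, so that $\xi$ corresponds to $-ih\,\partial_x$. The Poisson bracket is $\{p,q\}=p_\xi q_x-p_xq_\xi$.

\subsubsection*{Asymptotic notation} Implied constants may depend on the phase, on fixed symbols and cutoffs, and on $j,\eta,\eps$, but never on $M,N,T$ or the coefficients. We may always assume that $T$ is large.

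\subsection{Some facts from semiclassical analysis}\label{s:facts}
We use the following standard results; see \cite[Chapters 4 and 10]{Zw} and \cite{Ho}.
\begin{enumerate}
\item[(a)] For $p\in S$ the operator $\Op(p)$ is self-adjoint, and its norm is bounded by finitely many seminorms of $p$, uniformly in $h$.
\item[(b)] For $p,q\in S$ we have $\Op(p)\Op(q)=\Op(pq)+O(h)$, and
$$\tfrac ih[\Op(p),\Op(q)]=\Op(p\diamond q),$$
where $p\diamond q=\{p,q\}+O(h)$ in $S$. The Lie bracket $\diamond$ is continuous on $S$, uniformly in $h$.
\item[(c)] Let $a(x,y)$ be smooth and supported in a small neighbourhood of $\Omega$, and put
$$U_aw(y)=T^{1/2}\int a(x,y)e(Tf(x,y))w(x)\,dx .$$
Then $\|U_a\|\ll1$. If $p\in S$ has compact support, then $U_a\Op(p)=U_{a\cdot(p\circ\Phi)}+O(h)$, where $\Phi(x,y)=(x,-f_x(x,y))$.
\end{enumerate}

\section{Brackets of a phase}
For smooth functions $g_1,g_2$ near $\Omega$ define
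$$\{g_1,g_2\}_f=\frac{\partial_xg_1\,\partial_yg_2-\partial_yg_1\,\partial_xg_2}{f_{xy}}.$$
Since $f_x$ is strictly monotone in $y$, the map $\Phi$ is a diffeomorphism near $\Omega$. It pulls $d\xi\wedge dx$ back to $f_{xy}\,dx\wedge dy$, and so it carries $\{\,,\}_f$ to the Poisson bracket.

\begin{definition}
A \emph{word} of length $j$ is a sequence $\omega=(c_1,\dots,c_j)$ with $c_k\in\{1,2\}$. It has \emph{type} $(r,s)$ if it contains $r$ ones and $s$ twos. Writing $x_1=x$ and $x_2=y$, we put
$$g_\omega=\{x_{c_j},\{\cdots\{x_{c_2},x_{c_1}\}_f\cdots\}_f\}_f .$$
The phase $f$ is \emph{non-degenerate} if at each point of $\Omega$ there are arbitrarily long words $\omega$ with $g_\omega\neq0$.
\end{definition}

\begin{definition}
Given $M,N,T$, a word of type $(r,s)$ is \emph{$\eta$-admissible} if
$$(T/M)^r(T/N)^s\ge T^{1+\eta}.$$
\end{definition}

\begin{lemma}\label{l:monomial}
The phase $x^\theta y^\phi$, with $\theta\phi\ne0$, is non-degenerate unless $\{\theta,\phi\}=\{1,1/b\}$ for a positive integer $b$.
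\end{lemma}

\begin{proof}
In the coordinates $u=x^\theta$, $v=y^\phi$ we have $\{u,v\}_f=1$, $x=u^a$ and $y=v^b$, where $a=1/\theta$ and $b=1/\phi$. Thus
$$\{x,u^kv^l\}_f=al\,u^{k+a-1}v^{l-1},\qquad\{y,u^kv^l\}_f=-bk\,u^{k-1}v^{l+b-1}.$$
So every $g_\omega$ is either identically zero or nowhere zero. If $b$ is not a positive integer, we can bracket $y$ with $x$ any number of times without reaching zero. The same holds with the roles exchanged if $a$ is not a positive integer. If $a,b$ are integers at least $2$, then one of the two formulas takes any non-constant monomial with $k,l\ge0$ to a non-zero multiple of another such monomial.
\end{proof}

\begin{example}\label{ex:sharp}
Let $f=xy^{1/b}$ with $b$ a positive integer. Take $N=K^b$ and $T=MK$ with $K$ large, so that the kernel is $e(mn^{1/b})$. Let $\alpha_m=1$, and let $\beta$ be the indicator of the $b$-th powers. The bilinear form is then $\asymp MK\asymp T^{1/2}\|\alpha\|_2\|\beta\|_2$. With $M=N$ we get
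$$\Delta\gg T^{1/2}\qquad\text{at}\qquad M=N=T^{1-1/(b+1)}.$$
Hence (1) implies (2) in Theorem A. This phase has a non-vanishing bracket of type $(b,1)$, and $(T/M)^b(T/N)=T$. So the exponent $1+\eta$ in the definition of admissibility cannot be replaced by $1$ in the theorem below.
\end{example}

\section{The main result}
\subsection{Statement of the main theorem}
For $j\ge2$ and $0<\eta<1$ put
$$\delta(j,\eta)=\frac{\eta^2}{16j^22^j}.$$

\begin{theorem}\label{t:main}
Let $1\le M,N\le T^{1-\eta}$. Suppose that at each point of $\Omega$ there is an $\eta$-admissible word $\omega$ of length at most $j$ with $g_\omega\ne0$. Then
$$\Delta_f(M,N,T)\ll T^{1/2-\delta(j,\eta)}.$$
\end{theorem}

\begin{corollary}\label{c:main}
Let $f$ be non-degenerate. For each $\eta>0$ there is $\delta>0$ such that $\Delta_f(M,N,T)\ll T^{1/2-\delta}$ whenever $M,N\le T^{1-\eta}$.
\end{corollary}

\begin{proof}
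Every word of length at least $1+1/\eta$ is $\eta$-admissible. By compactness, finitely many such words suffice for all points of $\Omega$.
\end{proof}

Together with Lemma \ref{l:monomial} and Example \ref{ex:sharp}, this proves Theorem A. We deduce Theorem \ref{t:main} from the following uncertainty principle, which is proved in Section \ref{s:comm}. Write $M_1=M$ and $M_2=N$.

\begin{proposition}\label{p:up}
Let $1\le M_1,M_2\le T^{1-\eta}$, and let $\omega$ be an $\eta$-admissible word of length $j\ge2$. Fix $p_1,p_2\in S$ and a compactly supported $\chi\in S$ such that
$$g=\{p_{c_j},\{\cdots\{p_{c_2},p_{c_1}\}\cdots\}\}$$
does not vanish on the support of $\chi$. Put $C_i=e(M_i\Op(p_i))$. Suppose that
$$\|u_i\|\ll1,\qquad\|C_iu_i-u_i\|\ll M_i/T\qquad(i=1,2).$$
Then $\langle\Op(\chi)u_1,u_2\rangle\ll T^{-\delta(j,\eta)}$.
\end{proposition}

\subsection{The proof of Theorem \ref{t:main}}
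Normalize $\|\alpha\|_2=\|\beta\|_2=1$. There are only finitely many sets of words of length at most $j$, so we may regard the set of admissible ones as fixed. A word of length one is never admissible. By a partition of unity, it suffices to bound the form with an additional smooth weight $\chi_0(m/M,n/N)$, where one admissible $g_\omega$ does not vanish on the support of $\chi_0$.

Choose an even bump function $\varphi\ge0$ whose support is so small that $\hat\varphi>0$ on the ranges of $f_x$ and $f_y$ near $\Omega$. Put
$$u_1(x)=T^{1/2}\sum_m\alpha_m\varphi\big(T(x-m/M)\big),\qquad v(y)=T^{1/2}\sum_n\overline{\beta_n}\,\varphi\big(T(y-n/N)\big).$$
The bumps are disjoint, so $\|u_1\|,\|v\|\ll1$. Let $U=U_a$ with $a=\chi_0/(\hat\varphi(f_x)\hat\varphi(f_y))$. Taylor expansion around each point $(m/M,n/N)$ gives
\begin{equation}\label{e:form}
\langle Uu_1,v\rangle=T^{-1/2}\sum_{m,n}\alpha_m\beta_n\,\chi_0\Big(\frac mM,\frac nN\Big)e\Big(Tf\Big(\frac mM,\frac nN\Big)\Big)+O\big(T^{-3/2}(MN)^{1/2}\big).
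\end{equation}

Let $p_1\in S$ be a function of $x$ alone that equals $x$ near $[1,2]$. Let $p_2\in S$ have compact support and satisfy $p_2\circ\Phi=y$ near $\Omega$. Then $g\circ\Phi=g_\omega$ there. Choose $\chi$ with $\chi\circ\Phi=1$ on the support of $a$ and with $g\ne0$ on its own support. By fact (c),
$$U=U\Op(\chi)+O(h),\qquad yU=U\Op(p_2)+O(h).$$
Differentiating $e(tNy)\,U\,e(-tN\Op(p_2))$ in $t$, we deduce that $e(Ny)U=UC_2+O(N/T)$.

The supports of $u_1$ and $v$ lie within $O(1/T)$ of $\Z/M$ and $\Z/N$ respectively. Therefore $\|C_1u_1-u_1\|\ll M/T$ and $\|e(Ny)v-v\|\ll N/T$. It follows that $u_2=U^*v$ satisfies $\|u_2\|\ll1$ and $\|C_2u_2-u_2\|\ll N/T$. Proposition \ref{p:up} now gives
$$\langle Uu_1,v\rangle=\langle\Op(\chi)u_1,u_2\rangle+O(h)\ll T^{-\delta(j,\eta)},$$
and the theorem follows from \eqref{e:form}.\qed

\section{Matrix coefficients of iterated commutators}\label{s:comm}
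This section proves Proposition \ref{p:up} and does not depend on the phase $f$.

\subsection{Notations}
Let $(r,s)$ be the type of $\omega$, and put $K_i=T/M_i$ and $\gamma=\eta^2/(4j)$. We have $T^\eta\le K_i\le T$, and $K_1^rK_2^s=T^\kappa$ with $1+\eta\le\kappa\le j$. Define
$$\eps_i=K_i^{-(1-\gamma)/\kappa},\qquad L_i=\lfloor\eps_iK_i\rfloor,\qquad\eps_0=\max(\eps_1,\eps_2).$$
These choices give
\begin{equation}\label{e:par}
T\eps_1^r\eps_2^s=T^\gamma,\qquad h\le\eps_0\le T^{-2\gamma},\qquad L_i\ge T^{2\gamma}.
\end{equation}
Write $D(p)=i\Op(p)/h$. Then
$$[D(p),D(q)]=D(p\diamond q),\qquad C_i^{\,b}=\exp D(bp_i/K_i).$$
Thus $C_i^{\,b}$ quantizes a Hamiltonian flow for time $b/K_i$, which is $O(\eps_i)$ when $b\ll L_i$. Finally, put
$$Q_i=\E_{|b|\le L_i}C_i^{\,b},$$
the average being over integers. This is a self-adjoint contraction.

\subsection{A differencing lemma}
For a unitary $V$, an index $i$ and integers $b,b'$, define
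$$V^{(b)}=C_i^{-b}VC_i^{\,b},\qquad V[i;b,b']=\big(V^{(b)}\big)^{-1}V^{(b')}.$$

\begin{lemma}\label{l:diff}
Let $m\ge1$ and $L=L_i$. There is a random interval of integers $I\subset[-mL,mL]$ with $\E(1/|I|)\ll1/L$ such that, for every unitary $V$ and every $w$ with $\|w\|\le1$,
$$|\langle VQ_i^mw,Q_i^mw\rangle|^2\le\E_I\,\E_{b,b'\in I}\big\langle V[i;b,b']w,w\big\rangle .$$
\end{lemma}

\begin{proof}
Write $C=C_i$. Let $a,a'$ be uniform on the integers of $[-L,L]$, and let each of $c,c'$ be a sum of $m-1$ such variables, all independent. Then
$$\langle VQ_i^mw,Q_i^mw\rangle=\E\big\langle C^{(a'-a)+(c'-c)}\,V^{(a'+c')}w,w\big\rangle .$$
Condition on $d=a'-a$, $c$ and $c'$. The power of $C$ in front is then fixed, while $a'+c'$ is uniform on an interval $I$ with $2L+1-|d|$ elements. Hence the absolute value of the left side is at most $\E_I\|\E_{b\in I}V^{(b)}w\|$. Cauchy's inequality gives the stated bound. Each of the $4L+1$ values of $d$ has probability $|I|/(2L+1)^2$, so $\E(1/|I|)\ll1/L$.
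\end{proof}

Two properties of the random pair $(b,b')$ follow at once from the bound on $\E(1/|I|)$. First,
\begin{equation}\label{e:spread}
\mathbb P(|b-b'|\le H)\ll H/L\qquad(H\ge1).
\end{equation}
Second, by summing a geometric series, the function $F(t)=\E\,e^{i(b-b')t}$ satisfies
\begin{equation}\label{e:fejer}
0\le F(t)\le1,\qquad|t|F(t)\ll1/L\qquad(|t|\le1).
\end{equation}

\subsection{The leading term of a commutator}
Given integers $b_k,b_k'\ll L_{c_k}$, define
$$V_1=C_{c_1}^{\,b_1},\qquad V_k=V_{k-1}[c_k;b_k,b_k']\quad(2\le k\le j).$$
Put $\tau_1=b_1/K_{c_1}$, and $\tau_k=(b_k-b_k')/K_{c_k}$ for $k\ge2$.

\begin{lemma}\label{l:lead}
We have $V_j=\exp D(\tau_1\cdots\tau_j\,g)+O(T^{-\gamma})$.
\end{lemma}

\begin{proof}
We first justify the Baker--Campbell--Hausdorff formula in this setting. Let $W$ be a product of boundedly many factors $\exp D(q_l)$, where each $q_l$ is $O(\eps_0)$ in $S$. Let $Z$ be the Baker--Campbell--Hausdorff series of the $q_l$ in the Lie algebra $(S,\diamond)$, truncated after a fixed degree $J$. We claim that
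\begin{equation}\label{e:bch}
W=\exp D(Z)+O(\eps_0^{J+1}/h).
\end{equation}
Conjugation by a unitary preserves norms, so Taylor's formula gives
$$e^{D(p)}D(q)e^{-D(p)}=\sum_{n\le J}\frac{D(\ad_p^nq)}{n!}+O\big(\|D(\ad_p^{J+1}q)\|\big).$$
Replace each $q_l$ by $tq_l$, obtaining $W(t)$, $Z(t)$ and $\widetilde W(t)=\exp D(Z(t))$. The operator $W'W^{-1}$ is a sum of conjugates of the $D(q_l)$, and
$$\widetilde W'\widetilde W^{-1}=\int_0^1e^{uD(Z)}D(Z')e^{-uD(Z)}\,du .$$
By the Taylor formula and facts (a) and (b), each of these equals $D$ of a Lie polynomial of degree at most $J$ in the $q_l$, up to $O(\eps_0^{J+1}/h)$. The two polynomials agree, because they agree in the free nilpotent Lie algebra of step $J$. Hence $(\widetilde W^{-1}W)'\ll\eps_0^{J+1}/h$ for $0\le t\le1$, which proves \eqref{e:bch}.

It remains to compute the formal logarithm $\ell_k$ of $V_k$. Put $p=p_{c_k}$, $t=b_k/K_{c_k}$ and $t'=b_k'/K_{c_k}$. Then $\ell_k$ is the Baker--Campbell--Hausdorff series of $-e^{-t\ad_p}\ell_{k-1}$ and $e^{-t'\ad_p}\ell_{k-1}$. This series vanishes if $p=0$ or $\ell_{k-1}=0$, so each of its terms contains both $p$ and $\ell_{k-1}$. The terms that contain each exactly once add up to $\tau_k\,p\diamond\ell_{k-1}$.

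By induction, $\ell_j$ is the sum of
$$\tau_1\cdots\tau_j\;p_{c_j}\diamond(\cdots(p_{c_2}\diamond p_{c_1})\cdots)$$
and of terms of degree greater than $j$, each containing $p_1$ at least $r$ times and $p_2$ at least $s$ times. Every occurrence of $p_i$ carries a factor $O(\eps_i)$. Using (b) and $h\le\eps_0$, we find that the truncated series is
$$Z=\tau_1\cdots\tau_j\,g+O(\eps_1^r\eps_2^s\eps_0)\quad\text{in }S.$$
Now $\|e^{D(p)}-e^{D(q)}\|\le\|D(p-q)\|$, and $T\eps_1^r\eps_2^s\eps_0\le T^{-\gamma}$ by \eqref{e:par}. The lemma follows from \eqref{e:bch} with $J$ sufficiently large.
\end{proof}

\subsection{The proof of Proposition \ref{p:up}}
Put $w=\Op(\chi)u_1$. After scaling we may assume $\|w\|,\|u_2\|\le1$. Let $\rho=|\langle w,u_2\rangle|$ and $\delta=\delta(j,\eta)=\gamma/(4j2^j)$. We may assume that $\rho\ge T^{-\delta}$.

\subsubsection*{A chain of vectors}
By telescoping, $\|C_i^{\,b}u_i-u_i\|\ll|b|/K_i$. Since $[\Op(\chi),\Op(p_1)]=O(h)$, we also have $[\Op(\chi),C_1^{\,b}]\ll|b|/K_1$. Therefore
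\begin{equation}\label{e:inv}
Q_1^jw=w+O(\eps_0),\qquad Q_2^ju_2=u_2+O(\eps_0).
\end{equation}
It follows that $\|Q_2^jQ_1^jw\|\ge\rho/2$. The operator $G=Q_1^jQ_2^{2j}Q_1^j$ is positive, and $\langle Gw,w\rangle\ge(\rho/2)^2$. Jensen's inequality for the spectral measure of $w$ gives
$$\|G^jw\|\ge\langle G^jw,w\rangle\ge(\rho/2)^{2j}.$$

The operator $G^j$ is a product of $2j+1$ blocks. They are alternately powers of $Q_1$ and of $Q_2$, with exponents $j$ or $2j$. Break the reversed word $c_j,\dots,c_1$ into maximal runs of equal letters. Match these runs with consecutive blocks, read from the right, starting at the first block if $c_j=1$ and at the second if $c_j=2$. Split each matched block into as many positive powers as its run has letters.

This produces exponents $1\le m_k\le2j$ and vectors
$$w_j\in\{w,\;Q_1^jw\},\qquad w_{k-1}=Q_{c_k}^{m_k}w_k\quad(1\le k\le j),$$
all of norm at most one. The unused blocks on the left are contractions, so
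$$\sigma_0:=\|w_0\|^2\ge\|G^jw\|^2\gg\rho^{4j}.$$
Define $\sigma_1=\sigma_0/2$ and $\sigma_k=\sigma_{k-1}^2/2$ for $2\le k\le j-1$, and write $\sigma=\sigma_{j-1}$. Then
\begin{equation}\label{e:sigma}
\sigma\gg\rho^{j2^j}\ge T^{-\gamma/4},\qquad\sigma_1\cdots\sigma_{j-1}\gg\sigma^2 .
\end{equation}
In particular, $\sigma L_i$ is large for $i=1,2$.

\subsubsection*{Descent along the filtration}
We claim that the integers $b_k,b_k'$ can be chosen successively so that
\begin{equation}\label{e:ind}
|\langle V_kw_k,w_k\rangle|\ge\sigma_k,\qquad|\tau_k|\gg\sigma_k\eps_{c_k}\qquad(1\le k\le j-1).
\end{equation}

For $k=1$ we have $\sigma_0=\E\langle C_{c_1}^{\,b}w_1,w_1\rangle$, where $b$ is a sum of $2m_1$ independent uniform variables on $[-L_{c_1},L_{c_1}]$. For a small constant $c>0$, the event $|b|\le c\sigma_0L_{c_1}$ has probability at most $\sigma_0/2$. So some $b$ outside this event has $|\langle C_{c_1}^{\,b}w_1,w_1\rangle|\ge\sigma_0/2$, and we take it as $b_1$.

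Suppose that \eqref{e:ind} holds for $k-1$, where $2\le k\le j$. Since $w_{k-1}=Q_{c_k}^{m_k}w_k$, Lemma \ref{l:diff} gives
\begin{equation}\label{e:step}
\sigma_{k-1}^2\le\E\big\langle V_{k-1}[c_k;b,b']\,w_k,w_k\big\rangle .
\end{equation}
Let $k\le j-1$. By \eqref{e:spread}, the pairs with $|b-b'|\le c\sigma_{k-1}^2L_{c_k}$ contribute at most $\sigma_{k-1}^2/2$. So one of the remaining pairs satisfies \eqref{e:ind}, and the claim follows.

\subsubsection*{The last commutator}
We now use \eqref{e:step} with $k=j$ and keep the average. Write $L=L_{c_j}$ and
$$\vartheta=\frac{\tau_1\cdots\tau_{j-1}}{hK_{c_j}}.$$
By \eqref{e:par}, \eqref{e:sigma} and \eqref{e:ind},
$$\sigma^2T^\gamma\ll|\vartheta|L\ll T^\gamma .$$
In particular $\|\vartheta\Op(g)\|\ll T^{-\gamma}$. Lemma \ref{l:lead} says that
$$V_{j-1}[c_j;b,b']=\exp\big(i(b-b')\vartheta\Op(g)\big)+O(T^{-\gamma}),$$
and \eqref{e:inv} gives $w_j=w+O(\eps_0)$. Hence
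$$\sigma^2\le\big\langle F(\vartheta\Op(g))w,w\big\rangle+O(T^{-\gamma}).$$

Since $g$ does not vanish on the support of $\chi$, we have $\chi/g\in S$. By (b), it follows that $w=\Op(g)w'+O(h)$ with $\|w'\|\ll1$. The spectral theorem and \eqref{e:fejer} now give
$$\|F(\vartheta\Op(g))w\|\ll\frac1{|\vartheta|L}+h\ll\sigma^{-2}T^{-\gamma}.$$
Therefore $\sigma^4\ll T^{-\gamma}$. By \eqref{e:sigma}, we conclude that $\rho\ll T^{-\gamma/(4j2^j)}=T^{-\delta}$.\qed

\section{Two applications}
\subsection{Poisson formulas on powers of integers}
\begin{theorem}\label{t:poisson}
Let $A,B,\theta,\phi>0$ with $\theta+\phi>1$. Let $\mu=\sum a_\lambda\delta_\lambda$ be a tempered distribution supported on $\Lambda(A,\theta)$, and suppose that $\hat\mu=\sum b_\nu\delta_\nu$ is supported on $\Lambda(B,\phi)$.
\begin{enumerate}
\item If there is no positive integer $b$ with $\{\theta,\phi\}=\{1,1/b\}$, then $\mu=0$.
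\item Otherwise $\mu$ is a finite linear combination of translated and modulated Dirac combs.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (2) we may assume by symmetry that $\theta=1$. Then $\hat\mu$ is periodic and has discrete support, so it is a finite combination of translates of one Dirac comb.

Consider case (1). The gaps in both sets decay at most polynomially, so testing against narrow bumps shows that $a_\lambda$ and $b_\nu$ grow at most polynomially. Since $\theta+\phi>1$, we can fix $u\in(0,1)$ with $1-\phi<u<\theta$. For large $T$ put $R_1=T^u$ and $R_2=T^{1-u}$, and define $M,N$ by
$$AM^\theta=R_1,\qquad BN^\phi=R_2 .$$
Then $M,N\le T^{1-\eta}$ for some fixed $\eta>0$. Write $\lambda_m=Am^\theta$ and $\nu_n=Bn^\phi$, and put
$$\mathcal A^2=\sum_{M\le m\le2M}|a_{\lambda_m}|^2,\qquad\mathcal B^2=\sum_{N\le n\le2N}|b_{\nu_n}|^2 .$$

Fix a smooth $\varphi$ supported in $(1,2^\theta)$ with $\int\varphi=1$, and consider the test function
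$$\psi(t)=R_1^{-1}\varphi(t/R_1)\sum_{N\le n\le2N}\overline{b_{\nu_n}}\,e(-t\nu_n).$$
By Fourier inversion,
$$\sum_\lambda a_\lambda\psi(\lambda)=\sum_\nu b_\nu\sum_{N\le n\le2N}\overline{b_{\nu_n}}\,\hat\varphi\big(R_1(\nu_n-\nu)\big).$$
If $\nu\ne\nu_n$, then $R_1|\nu_n-\nu|\gg R_1R_2/N\ge T^\eta$. So the right side is $\mathcal B^2+O_J(T^{-J})$ for every $J$. On the left we have
$$\lambda_m\nu_n=T(m/M)^\theta(n/N)^\phi,$$
so Theorem A applies. It gives
$$R_1\mathcal B^2\ll T^{1/2-\delta}\mathcal A\mathcal B+T^{1-J}.$$
Exchanging the roles of $\mu$ and $\hat\mu$, we obtain the same bound for $R_2\mathcal A^2$.

Now $2T^{1/2}\mathcal A\mathcal B\le R_1\mathcal B^2+R_2\mathcal A^2$. Adding the two bounds, we can absorb the first term for large $T$, and we get $\mathcal A^2\ll_JT^{1-J}$. Thus $a_\lambda$ decays rapidly as $\lambda\to+\infty$. Applying this to the reflection of $\mu$ gives the same as $\lambda\to-\infty$. So $\hat\mu$ is a continuous function. Its support is discrete, and therefore it vanishes.
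\end{proof}

The exceptional exponents do occur: the Dirac comb on $\Z$ is a Poisson formula on $(\Lambda(1,1),\Lambda(1,1/b))$ for every positive integer $b$.

\subsection{The proof of Theorem C}\label{s:short}
We may assume that $\eta<1/2$. Let $\delta_0\in(0,1/2)$ be a saving in Theorem A for the phase $x^{-1/2}y^{1/2}$ and the parameter $\eta/2$, and put $\delta=\min(\delta_0,\eta)/16$. It suffices to show that
$$\sum_{M\le m\le2M}\alpha_m\sum_{X<mn\le X+Y}\lambda(n)\ll YX^{-2\delta}$$
whenever $1\le M\le X^{1/2-\eta}$ and $|\alpha_m|\le1$.

We use Deligne's bound $\lambda(n)\ll n^\eps$ and the truncated Voronoi formula (see \cite[Theorem 1.1]{Ju} and apply partial summation). It states that, for $1\le Z\ll z$,
$$\sum_{n\le z}\lambda(n)=\frac{z^{1/4}}{\pi\sqrt2}\sum_{n\le Z}\frac{\lambda(n)}{n^{3/4}}\cos\Big(4\pi\sqrt{nz}-\frac\pi4\Big)+O\big(z^{1/2+\eps}Z^{-1/2}\big).$$
Take $z=t/m$ with $X\le t\le X+Y$, and $Z=MX^{8\delta}$. After summing over $m$, the error terms contribute $O(X^{1/2-4\delta+\eps})$, which is acceptable.

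We bound the difference of the main terms at $t=X+Y$ and $t=X$ by $Y$ times the supremum of their derivative in $t$. Consider a dyadic range $N\le n\le2N$ with $N\le Z$, and put $T=2(Nt/M)^{1/2}$. Then
$$X^{1/4}\le T\ll X^{1/2+4\delta},\qquad N\ll T^2M/X\ll TX^{-3\eta/4}.$$
The oscillating factors are $e(\pm T(m/M)^{-1/2}(n/N)^{1/2})$. So this range contributes to the derivative an amount
$$\ll X^\eps\,\frac TX\Big(\frac XM\Big)^{1/4}N^{-3/4}(MN)^{1/2}\Delta\ll X^{-1/2+\eps}\,T^{1/2}\Delta .$$

If $T\le X^{1/2-\eta/2}$, then \eqref{e:ls} gives $\Delta\ll(T+M)^{1/2}$, and the contribution is $O(X^{-\eta/2+\eps})$. Otherwise $M,N\le T^{1-\eta/2}$, and Theorem A gives $\Delta\ll T^{1/2-\delta_0}$. The contribution is then $O(X^{4\delta-\delta_0/2+\eps})$. In both cases it is $O(X^{-3\delta})$, and summing over the dyadic ranges completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{BR} R. Balasubramanian and R. Raghunathan. Beyond the extended Selberg class: $1<d_F<2$. Preprint.

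\bibitem{BI} E. Bombieri and H. Iwaniec. On the order of $\zeta(\frac12+it)$. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 13:449--472, 1986.

\bibitem{BD} J. Bourgain and S. Dyatlov. Spectral gaps without the pressure condition. \emph{Ann. of Math. (2)}, 187:825--867, 2018.

\bibitem{DN} C. M. Dawson and M. A. Nielsen. The Solovay--Kitaev algorithm. \emph{Quantum Inf. Comput.}, 6:81--95, 2006.

\bibitem{FI} \'E. Fouvry and H. Iwaniec. Exponential sums with monomials. \emph{J. Number Theory}, 33:311--333, 1989.

\bibitem{GK} S. W. Graham and G. Kolesnik. \emph{Van der Corput's method of exponential sums}. Cambridge University Press, 1991.

\bibitem{Gu} A. P. Guinand. Concordance and the harmonic analysis of sequences. \emph{Acta Math.}, 101:235--271, 1959.

\bibitem{Ho} L. H\"ormander. Oscillatory integrals and multipliers on $FL^p$. \emph{Ark. Mat.}, 11:1--11, 1973.

\bibitem{Ju} M. Jutila. \emph{Lectures on a method in the theory of exponential sums}. Tata Institute of Fundamental Research, 1987.

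\bibitem{KP} J. Kaczorowski and A. Perelli. On the structure of the Selberg class, VII: $1<d<2$. \emph{Ann. of Math. (2)}, 173:1397--1441, 2011.

\bibitem{KNS} A. Kulikov, F. Nazarov and M. Sodin. Fourier uniqueness and non-uniqueness pairs. arXiv:2306.14013.

\bibitem{LO} N. Lev and A. Olevskii. Quasicrystals and Poisson's summation formula. \emph{Invent. Math.}, 200:585--606, 2015.

\bibitem{Me} Y. Meyer. Measures with locally finite support and spectrum. \emph{Proc. Natl. Acad. Sci. USA}, 113:3152--3158, 2016.

\bibitem{RV} D. Radchenko and M. Viazovska. Fourier interpolation on the real line. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 129:51--81, 2019.

\bibitem{RaSo} J. P. G. Ramos and M. Sousa. Fourier uniqueness through powers of integers. \emph{J. Eur. Math. Soc.}, 24:4327--4351, 2022.

\bibitem{RS} O. Robert and P. Sargos. Three-dimensional exponential sums with monomials. \emph{J. Reine Angew. Math.}, 591:1--20, 2006.

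\bibitem{Zw} M. Zworski. \emph{Semiclassical analysis}. American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
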